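\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\title{Existence and continuity of minimal area metrics\\ on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the conformal metric of least area on a Riemann surface, among those in which every non-contractible loop has length at least one. On a closed surface this metric is known to exist in a generalized sense, with a square integrable conformal factor. We prove that the factor is continuous, belongs to $W^{1,2}$, and defines a true distance. As a consequence, the optimal systolic ratio of every closed orientable surface of positive genus is attained by a metric with continuous conformal factor. For punctured surfaces of any genus, we prove that Zwiebach's minimal area metrics exist, are continuous, have flat cylindrical ends and are preserved by plumbing. The basic estimate is obtained by mixing the solution of the dual problem with its inner variations.
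\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface of positive genus and $g$ a smooth metric in its conformal class. The minimal area problem asks for the metric $\rho^2g$ whose factor $\rho$ solves
\begin{equation}\label{eq:pb}
\min\Big\{\int_\Sigma\sigma^2\dd A\ :\ \int_\gamma\sigma\dd s\ge1\ \text{ for every non-contractible loop }\gamma\Big\}.
\end{equation}
Minimizing also over the conformal class gives the best constant in the systolic inequality \cite{Gromov}. In closed string field theory, the solutions of a variant of \eqref{eq:pb} on punctured surfaces were proposed by Zwiebach as the string diagrams \cite{Z91,Z93}.

The problem is convex, and has a generalized solution: an $L^2$ function which satisfies the constraint for almost every loop in the sense of Fuglede \cite{Fuglede}. The difficulty is to show that this function is a metric in a more usual sense. In systolic geometry the question goes back to Gromov \cite{Gromov}, whose extremal metrics are generalized ones, with an $L^2$ factor. Bavard \cite{Bavard} gave a dual criterion for extremality. Calabi \cite{Calabi} and Bryant \cite{Bryant} studied the local structure of extremals under smoothness assumptions. Katz and Sabourau \cite{KS}, who recall the history of the regularity problem, solved it within the class of nonpositively curved metrics. Without a curvature constraint, we know of no general result on the continuity or the differentiability of the factor.

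For Zwiebach's problem, the solutions in genus zero are given by quadratic differentials \cite{Z91}, but in higher genus this is not always so. Wolf and Zwiebach \cite{WZ} showed that minimal area metrics have flat cylindrical ends and are preserved by plumbing, under the assumption that they exist as sufficiently regular metrics. Headrick and Zwiebach \cite{HZ} reformulated the problem as a pair of local convex programs, suited to numerical study. The existence question has, to our knowledge, remained open; see also \cite{CZ}.

Here we prove that \eqref{eq:pb} always has a continuous solution, which belongs to $W^{1,2}$ and induces the topology of the surface (Theorem~\ref{thm:main}). We deduce the existence of continuous extremal systolic metrics (Theorem~\ref{thm:sys}). We also solve Zwiebach's problem in every genus, and obtain the conclusions of \cite{WZ} unconditionally (Theorem~\ref{thm:punct}).

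The method comes from image denoising. Chambolle and {\L}asica \cite{CL}, using a competitor due to Valkonen \cite{Valkonen}, control the jumps of the minimizer of a nonsmooth convex functional by comparing it with a convex combination of itself and an inner variation. All they need from the nonsmooth term is its regularity along inner variations. Problem \eqref{eq:pb} lacks this regularity, because pulling back a conformal metric by $\Phi$ costs the operator norm of $D\Phi$. Its dual, however, has it. Up to a constant, $\rho$ is the element $w$ of least $L^2$ norm in a convex set, formed by the densities of random non-contractible loops. Moving the loops by $z\mapsto z+\tau X(z)$ gives another element $w_\tau$, and comparing $w$ with $w+\vartheta(w_\tau-w)$ gives
\[
\|w_\tau-w\|^2+\|w_{-\tau}-w\|^2\le\|w_\tau\|^2+\|w_{-\tau}\|^2-2\|w\|^2.
\]
Although $w$ is a priori only in $L^2$, a change of variables shows that the right-hand side is $O(\tau^2)$. Hence $w\in W^{1,2}$. Related difference quotient arguments have been used for incompressible flows \cite{Brenier} and for congested transport \cite{BCS}.

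This computation is done in Section~\ref{sec:main}. Its error term involves only $\db X$, so that it contains a family of Carleman inequalities. In Section~\ref{sec:lower} these give a lower bound for lengths. The space $W^{1,2}$ just fails to embed in $C^0$, and the gap is closed in Section~\ref{sec:cont}: shortest loops lie in finitely many homotopy classes, so at small scales they have finitely many directions, and this can be exploited through a kinetic equation. Sections~\ref{sec:sys} and~\ref{sec:punct} contain the two applications.

\section{Preliminaries}

\subsection{Notation}

All surfaces are oriented, and carry a conformal structure represented by a smooth metric $g$. A \emph{loop} is a rectifiable closed curve; it is \emph{essential} if it is not contractible. A \emph{metric} is a Borel function $\sigma\ge0$, and we write
\[
\ell_\sigma(\gamma)=\int_\gamma\sigma\dd s,\qquad A(\sigma)=\|\sigma\|^2=\int\sigma^2\dd A .
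\]
The infimum of $\ell_\sigma$ over rectifiable paths from $x$ to $y$ is $d_\sigma(x,y)$. A metric is \emph{admissible} if $\ell_\sigma(\gamma)\ge1$ for all essential loops. It is \emph{almost admissible} if there is a metric $G\in L^2_\loc$ such that this holds for all essential loops with $\ell_G(\gamma)<\infty$.

In a holomorphic chart we use the same letter $\sigma$ for the coefficient of $|\mathrm dz|$, so that lengths and $L^2$ products are computed with the Euclidean structure. We write $\partial=\partial_z$ and $\db=\partial_{\bar z}$. Unit vectors are written $e=\exp(i\theta)\in\bS^1$, and $e^\perp=ie$. The mean of $u$ on a disc $B$ is $u_B$. Norms without a subscript are $L^2$ norms.

\subsection{Lengths in a Sobolev metric}

For $0\le\rho\in W^{1,2}_\loc$ we always use the precise representative $\rho(x)=\limsup_{r\to0}\rho_{B_r(x)}$. We recall some standard facts, see \cite[Ch.~4]{EG}. There is a set $N$ with $\cH^{1/2}(N)=0$ such that
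\begin{equation}\label{eq:leb}
\fint_{B_r(x)}|\rho-\rho(x)|^4\to0\quad\text{as } r\to0,\qquad x\notin N .
\end{equation}
In particular lengths do not depend on the choice of charts. The precise representative is absolutely continuous on almost every circle with a given center, and coincides with the trace on smooth arcs. Hence, for piecewise smooth $\gamma$, the length $\ell_\rho(\gamma)$ is continuous under weak convergence of $\rho$ in $W^{1,2}_\loc$, and $\ell_\rho(\Phi\circ\gamma)\to\ell_\rho(\gamma)$ when the diffeomorphism $\Phi$ tends to the identity in $C^1$. For every segment $S\subset B_r$,
\begin{equation}\label{eq:trace}
\int_S|\rho-\rho_{B_r}|\dd s\le Cr\|\nabla\rho\|_{L^2(B_r)} .
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $0\le\rho\in W^{1,2}_\loc$ on a surface without boundary. If $\ell_\rho\ge1$ on piecewise smooth essential loops, then $\rho$ is admissible.
\end{lemma}

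\begin{proof}
Lift an essential loop to a path $\gamma\colon[0,T]\to\widetilde\Sigma$ in the universal cover, parametrized by arclength. Let $u(y)$ be the infimum of $\ell_\rho$ over piecewise smooth paths from $\gamma(0)$ to $y$. Then $u(\gamma(0))=0$ and $u(\gamma(T))\ge1$. In a chart, $|u(y)-u(y')|\le\ell_\rho([y,y'])$. So $u$ is locally $\frac12$-H\"older, and $|\nabla u|\le\rho$ a.e. In particular $u(N)$ is Lebesgue negligible.

If $x\notin N$, by \eqref{eq:leb} the functions $(u(x+r\,\cdot)-u(x))/r$ are bounded in $W^{1,4}(B_1)$, and their uniform limits are $\rho(x)$-Lipschitz. Hence the Dini derivatives of $f=u\circ\gamma$ are bounded in absolute value by $\rho\circ\gamma$ on $E=\{\gamma\notin N\}$. This implies $|f(E)|\le\int_E\rho\circ\gamma$. The rest of the range of $f$ is contained in $u(N)$, and the range contains $[0,1]$. Thus $\ell_\rho(\gamma)\ge1$.
\end{proof}

\subsection{Loops in a cylinder}

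On $\bC/\bZ$ we write $z=x_1+ix_2$, and call $x_2$ the height.

\begin{lemma}\label{lem:cyl}
Let $\sigma$ be an admissible metric on a cylinder $Z=\{a<x_2<b\}\subset\bC/\bZ$.
\begin{itemize}
\item[(i)] A loop with winding number $k$ has $\sigma$-length at least $|k|$.
\item[(ii)] If $\sigma\in L^2_\loc$, there is $v\in W^{1,2}_\loc(Z)$ such that $|\nabla(x_1+v)|\le\sigma$ a.e.
\end{itemize}
\end{lemma}

\begin{proof}
By Hopf's chord theorem \cite{Hopf}, a plane path from $z$ to $z+k$, with $k\in\bZ\setminus\{0\}$, contains two points which differ by $1$. So a loop with winding number $k$, $|k|\ge2$, splits into loops with winding numbers $\pm1$ and $k\mp1$. By induction on $j$, its length is at least $\min\{|k|,j\}$. This proves (i).

If $\sigma$ is continuous, let $d$ be the $\sigma$-distance on the covering strip, and set $u(z)=\inf_{k\in\bZ}(d(z_0,z+k)-k)$. By (i), $u$ is finite. Moreover $u(z+1)=u(z)+1$ and $|\nabla u|\le\sigma$, so we take $v=u-x_1$. In general we apply this to the mollifications of $\sigma$, which are admissible on slightly shorter cylinders, and pass to a weak limit after subtracting constants.
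\end{proof}

Conversely, a metric as in the conclusion of (ii) is almost admissible on $Z$. Indeed, by Fuglede's theorem \cite{Fuglede}, a function in $W^{1,2}_\loc$ is absolutely continuous, and satisfies the chain rule, along all curves on which a suitable $G\in L^2$ is integrable.

\subsection{The dual problem}\label{sec:dual}

Let $\Sigma$ be compact, connected and not simply connected, possibly with boundary. We use the duality between extremal length and measures on curves, see \cite{Bavard,CJS,ADS}. If $Q$ is a probability measure on $C(\bR/\bZ;\Sigma)$ concentrated on essential loops, its \emph{intensity} is the measure $i_Q$ on $\Sigma$ defined by $\int\sigma\dd i_Q=\int\ell_\sigma(\gamma)\dd Q(\gamma)$. Let
\[
\cW=\{w\in L^2(\Sigma)\ :\ i_Q\le w\dd A\ \text{ for some such }Q\}.
\]
This set is convex. It is also closed. Indeed, let $w_j\to w$, and parametrize the loops of the corresponding $Q_j$ with constant speed. Their mean length is bounded, so $(Q_j)$ is tight. Uniform limits of non-contractible curves are non-contractible, and $\ell_\sigma$ is lower semicontinuous for continuous $\sigma$. Hence any limit $Q$ satisfies $i_Q\le w\dd A$.

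Next, let $\gamma$ be a piecewise smooth essential loop in the interior $\Sigma^\circ$. Choose smooth vector fields $Y_1,\dots,Y_m$, compactly supported in $\Sigma^\circ$, which span the tangent plane along $\gamma$. Let $\Phi_a$ be the time-one flow of $\sum a_jY_j$, and let $a$ be random, with a smooth density supported in $\{|a|<\varepsilon\}$. For small $\varepsilon$ the maps $a\mapsto\Phi_a(x)$, $x\in\gamma$, are submersions. So the law of $\Phi_a\circ\gamma$ has an intensity with bounded density $w_{\gamma,\varepsilon}\in\cW$.

Thus $\cW$ has an element $w$ of least norm. By minimality $w\dd A=i_Q$ for some $Q$, and in particular $w\neq0$. We fix $Q$ and define
\[
\rho=w/\|w\|^2 .
\]
If $\sigma\in L^2$ is almost admissible, then $\int\ell_G\dd Q=\int Gw<\infty$. Hence $\int\sigma w\ge1$, that is, $\int\sigma\rho\ge\int\rho^2$. Therefore
\begin{equation}\label{eq:min}
A(\sigma)\ge A(\rho)+\|\sigma-\rho\|^2\qquad\text{for every almost admissible }\sigma .
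\end{equation}
In a chart, with loops parametrized by Euclidean arclength, we disintegrate
\begin{equation}\label{eq:nu}
\iint F(\gamma(t),\dot\gamma(t))\dd t\dd Q(\gamma)=\int w(x)\int_{\bS^1}F(x,e)\dd\nu_x(e)\dd x,
\end{equation}
where the $\nu_x$ are probability measures. Their moments are $m_k(x)=\int\bar e^{\,k}\dd\nu_x(e)$.

\section{Main result and the Sobolev estimate}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed Riemann surface of positive genus. Then \eqref{eq:pb} has a continuous solution $\rho$, and every other solution equals $\rho$ a.e. Moreover:
\begin{itemize}
\item[(i)] $\rho\in W^{1,2}(\Sigma)$, and $|\rho(x)-\rho(y)|\le C|\log d_g(x,y)|^{-\alpha}$ for $d_g(x,y)\le\frac12$, where $\alpha>0$ is an absolute constant.
\item[(ii)] $\rho>0$ a.e., and $d_\rho$ is a distance which induces the topology of $\Sigma$. More precisely, if $B$ is the $g$-ball with center $x$ and radius $d_g(x,y)$, then
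\[
C^{-1}\|\rho\|_{L^2(B)}\le d_\rho(x,y)\le C\|\rho\|_{L^2(B)} .
\]
\item[(iii)] Every point lies on a non-contractible closed curve of $d_\rho$-length one.
\end{itemize}
\end{thm}

In the terminology of \cite{DS}, (ii) says that $\rho^2$ is a strong $A_\infty$ weight. The proof is completed in Section~\ref{sec:end}. In the present section we allow $\Sigma$ to have a boundary, as in Section~\ref{sec:dual}, and prove the following estimate.

\begin{prop}\label{prop:sob}
We have $\rho\in W^{1,2}_\loc(\Sigma^\circ)$, and $\rho$ is admissible on $\Sigma^\circ$. If $h$ is holomorphic and without zeros on an open subset $U$ of a chart, and $\eta$ is Lipschitz with compact support in $U$, then
\begin{equation}\label{eq:C}
\big\|\eta\nabla(|h|\rho)\big\|\le2\,\big\||h|\rho\nabla\eta\big\|,\qquad\text{and hence}\qquad
\big\|\nabla(\eta|h|\rho)\big\|\le3\,\big\||h|\rho\nabla\eta\big\| .
\end{equation}
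\end{prop}

We first prove two lemmas. The first one is the form taken here by the mixed variations of \cite{Valkonen,CL}.

\begin{lemma}\label{lem:mix}
If $w'\in\cW$, then $\|w'-w\|^2\le\|w'\|^2-\|w\|^2$ and $\int\rho w'\ge1$.
\end{lemma}

\begin{proof}
For $\vartheta\in[0,1]$ we have $\|w+\vartheta(w'-w)\|^2\ge\|w\|^2$. Letting $\vartheta\to0$ gives $\int w(w'-w)\ge0$, which is equivalent to each of the claims.
\end{proof}

Let $X\in C_c^\infty(U;\bC)$. For small $\tau\in\bC$, extend $\Phi_\tau(z)=z+\tau X(z)$ by the identity to a diffeomorphism of $\Sigma$. Let $w_\tau\in\cW$ be the density of the intensity of the image of $Q$ under $\gamma\mapsto\Phi_\tau\circ\gamma$. The next lemma does not use minimality.

\begin{lemma}\label{lem:inner}
As $t\to0^+$,
\begin{equation}\label{eq:second}
\sum_{\lambda^4=1}\big(\|w_{t\lambda}\|^2-\|w\|^2\big)\le8t^2\|w\,\db X\|^2+O(t^3),
\end{equation}
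and $(w_{t\lambda}-w)/t\to-\re(\lambda W)$ in distributions, where $W=2X\partial w+w\,\partial X-m_2w\,\db X$.
\end{lemma}

\begin{proof}
By \eqref{eq:nu}, for every real test function $\varphi$,
\begin{equation}\label{eq:push}
\int\varphi\,w_\tau=\int\varphi(\Phi_\tau(x))\,w(x)\int|D\Phi_\tau(x)e|\dd\nu_x(e)\dd x .
\end{equation}
Put $\mu=\tau\db X/(1+\tau\partial X)$. Then
\[
|D\Phi_\tau e|=|1+\tau\partial X|\,|1+\mu\bar e^{\,2}|,\qquad\det D\Phi_\tau=|1+\tau\partial X|^2(1-|\mu|^2).
\]
A change of variables and Jensen's inequality give
\[
\int_Uw_\tau^2=\int_U\frac{w^2}{1-|\mu|^2}\Big(\int|1+\mu\bar e^{\,2}|\dd\nu_x\Big)^2
\le\int_Uw^2\,\frac{1+2\re(\mu m_2)+|\mu|^2}{1-|\mu|^2}.
\]
The last fraction equals $1+2\re(\mu m_2)+2|\tau\db X|^2+O(|\tau|^3)$. Since $\mu=\tau\db X-\tau^2\partial X\db X+O(|\tau|^3)$, the sum of $\mu$ over $\tau=t\lambda$ is $O(t^3)$. This proves \eqref{eq:second}.

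The derivative of \eqref{eq:push} at $t=0$, for $\tau=t\lambda$, is $\re\lambda\int w\,(2X\partial\varphi+\varphi\,\partial X+\varphi\,m_2\db X)$. This is the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sob}]
By the two lemmas, $\sum_\lambda\|(w_{t\lambda}-w)/t\|^2\le8\|w\,\db X\|^2+O(t)$. Since $\sum_\lambda(\re\lambda W)^2=2|W|^2$, we find that $W\in L^2$ and $\|W\|\le2\|w\,\db X\|$. As $|m_2|\le1$,
\[
\|2X\partial\rho+\rho\,\partial X\|\le3\|\rho\,\db X\| .
\]
Since $\rho$ is real, this shows that $\rho\in W^{1,2}_\loc$. Take $X=\eta h$ with $\eta$ smooth and real. Then
\[
2X\partial\rho+\rho\,\partial X=\eta(2h\partial\rho+\rho h')+\rho h\,\partial\eta,\qquad\db X=h\,\db\eta .
\]
Here $|2h\partial\rho+\rho h'|=|\nabla(|h|\rho)|$ and $|\partial\eta|=|\db\eta|=\frac12|\nabla\eta|$. This gives \eqref{eq:C}, which extends to Lipschitz $\eta$ by approximation.

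Finally, let $\gamma$ be a piecewise smooth essential loop in $\Sigma^\circ$. By Lemma~\ref{lem:mix}, $\int\rho\,w_{\gamma,\varepsilon}\ge1$. The left-hand side is an average of $\ell_\rho(\Phi_a\circ\gamma)$ over $|a|<\varepsilon$, and so tends to $\ell_\rho(\gamma)$ as $\varepsilon\to0$. We conclude by Lemma~\ref{lem:smooth}.
\end{proof}

\section{A lower bound for lengths}\label{sec:lower}

In this section we only use that $0\le\rho\in W^{1,2}_\loc$ satisfies \eqref{eq:C} on a connected surface without boundary, and that $\rho\not\equiv0$. The first lemma is the usual passage from a Carleman inequality to doubling.

\begin{lemma}\label{lem:doub}
For $x$ in a compact subset of a chart and $r$ small, $0<\int_{B_{2r}(x)}\rho^2\le C\int_{B_r(x)}\rho^2$.
\end{lemma}

\begin{proof}
Take $x=0$, let $\overline{B_{2R}}$ lie in the chart, and put $I(r)=r^{-2}\int_{B_{2r}\setminus B_r}\rho^2$. For $r\le R/8$, apply \eqref{eq:C} with $h=z^{-k}$, $k\in\mathbb N$, and a cut-off $\eta$ equal to $1$ on $B_R\setminus B_{2r}$ and to $0$ outside $B_{2R}\setminus B_r$. Poincar\'e's inequality for $\eta|h|\rho$, in $B_{4r}$ and in $B_{2R}$, gives
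\begin{equation}\label{eq:three}
(4r)^{-2k}I(2r)+(R/2)^{-2k}I(R/4)\le C_0\big(r^{-2k}I(r)+R^{-2k}I(R)\big),
\end{equation}
with $C_0$ absolute. If $I(r)=0$, letting $k\to\infty$ shows that $I(R/4)=0$. So if $\rho$ vanishes near $x$, it vanishes on a disc around $x$ whose radius is locally bounded below. By connectedness, $\rho$ vanishes on no open set.

We can therefore choose $k$, locally uniformly in $x$, such that $4^kI(R/4)\ge C_0I(R)$. Then \eqref{eq:three} gives $I(2r)\le16^kC_0I(r)$ for all $r\le R/8$. It remains to sum over dyadic radii.
\end{proof}

\begin{lemma}\label{lem:curve}
Suppose that $B_{40r}$ lies in a chart and that $\int_{B_{40r}}\rho^2\le M\int_{B_{3r}\setminus B_{2r}}\rho^2$. Then every rectifiable path $\gamma$ from $0$ to $\partial B_r$ satisfies $\ell_\rho(\gamma)\ge c(M)\|\rho\|_{L^2(B_{3r}\setminus B_{2r})}$, with $c(M)>0$.
\end{lemma}

\begin{proof}
By scaling, let $r=1$ and $\int_{B_3\setminus B_2}\rho^2=1$. By \eqref{eq:C} with $h=1$, $\int_{B_4}|\nabla\rho|^2\le CM$. Stop $\gamma$ when it first reaches $\partial B_1$, and let $\Gamma$ be its image. Suppose that $\ell_\rho(\gamma)\le\varepsilon$, with $\varepsilon$ small.

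Let $D=B_\delta(y)$, with $y\in\Gamma$ and $\delta\le\frac12$. The path meets every circle $\partial B_t(y)$, $t<\delta$. For a.e.\ $t$, the maximum of $\rho$ on this circle is at most its value at a point of $\Gamma$ plus $\int_{\partial B_t(y)}|\nabla\rho|$. Integrating in $t$ gives
\[
\frac1{2\pi\delta}\int_D\rho\le\int_{\gamma\cap D}\rho\dd s+\int_D|\nabla\rho| .
\]
By Poincar\'e's inequality, $\int_D\rho^2\le C(\int_{\gamma\cap D}\rho\dd s)^2+C\delta^2\int_D|\nabla\rho|^2$. Summing over a covering with bounded overlap, we obtain
\[
\int_{\{\operatorname{dist}(\cdot,\Gamma)<\delta\}}\rho^2\le C\varepsilon^2+CM\delta^2\le CM\delta^2\qquad\text{for }\varepsilon\le\delta\le\tfrac14 .
\]
Let $\eta_0$ be equal to $0$ at distance at most $\varepsilon$ from $\Gamma$, to $1$ at distance at least $\sqrt\varepsilon$, and affine in the logarithm of the distance in between. A dyadic summation gives $\int\rho^2|\nabla\eta_0|^2\le CM/|\log\varepsilon|$.

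Let $\phi$ be the conformal map from the unbounded component $\Omega$ of $\bC\setminus\Gamma$ onto $\{|z|>1\}$ which fixes $\infty$. The function $\log|\phi|$ is the Green function of $\Omega$, and the logarithmic capacity of $\Gamma\subset\overline{B_1}$ lies in $[\frac14,1]$. Hence $|z|-1\le|\phi(z)|\le4(|z|+1)$.

Apply \eqref{eq:C} in $\Omega\cap B_{40}$ with $h=\phi^{-k}$ and $\eta=\eta_0\eta_1$, where $\eta_1$ is a cut-off between $B_{33}$ and $B_{34}$. We have $|h|\le1$ in $\Omega$, $|h|\ge16^{-k}$ on $B_3\setminus B_2$, and $|h|\le32^{-k}$ outside $B_{33}$. Poincar\'e's inequality in $B_{34}$ then gives
\[
1\le CM\big(16^{2k}/|\log\varepsilon|+4^{-k}\big).
\]
Choosing $k$ large in terms of $M$, we obtain a lower bound for $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii)]
By compactness it suffices to consider nearby points. By Lemma~\ref{lem:doub}, the assumption of Lemma~\ref{lem:curve} holds at all small scales with a fixed $M$, and the lower bound for $d_\rho$ follows. The upper bound follows from \eqref{eq:trace}, \eqref{eq:C} with $h=1$, and doubling. The last two, with Sobolev's inequality, also give $(\fint_B\rho^4)^{1/2}\le C\fint_B\rho^2$. By H\"older's inequality $\{\rho>0\}$ thus fills a fixed fraction of every small disc, and so has full measure.
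\end{proof}

\section{Continuity}\label{sec:cont}

From now on, and until the end of Section~\ref{sec:sys}, $\Sigma$ is closed. Since $\rho$ is admissible and $\int\ell_\rho\dd Q=\int\rho w=1$, we have $\ell_\rho(\gamma)=1$ for $Q$-a.e.\ $\gamma$. We work in a chart whose image is a disc $U$, and which extends to a larger disc.

\subsection{The shortest loops}

\begin{lemma}\label{lem:kin}
Along $Q$-a.e.\ loop, parametrized by arclength in $U$, the function $p=\rho(\gamma)\dot\gamma$ has a locally absolutely continuous representative, and $\dot p=\nabla\rho(\gamma)$. Moreover, for all $\Psi\in C_c^\infty(U\times\bS^1)$,
\begin{equation}\label{eq:kin}
\iint\big(\rho\;e\cdot\nabla_x\Psi+\partial_\theta\Psi\;e^\perp\!\cdot\nabla\rho\big)\dd\nu_x(e)\dd x=0,
\end{equation}
and for all Lipschitz $\chi$ with compact support in $U$ and all even $k$,
\begin{equation}\label{eq:mom}
\|\nabla(\chi\rho\,m_k)\|\le C(1+k^2)\|\rho\nabla\chi\| .
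\end{equation}
\end{lemma}

\begin{proof}
Let $H\in L^2$ be the maximal function of $|\nabla\rho|$. At a.e.\ $x$, we have $\fint_{B_r(x)}|\rho-\rho(x)|\le CrH(x)$ for small $r$, and $\rho$ is differentiable in the $L^1$ sense. Since $w\in L^2$, for $Q$-a.e.\ $\gamma$ these properties hold at $\gamma(t)$ for a.e.\ $t$, and $H\circ\gamma$ is integrable.

Fix such a loop with $\ell_\rho(\gamma)=1$, a test function $\psi(t)$ supported where $\gamma\in U$, and $v_0\in\bR^2$. The loops $\gamma+\tau\psi v$ have $\rho$-length at least one. We average over $v\in B_1(v_0)$, compare \cite{FM}. For a.e.\ $t$,
\[
\fint_{B_1(v_0)}\rho(\gamma+\tau\psi v)\,|\dot\gamma+\tau\dot\psi v|\dd v=\rho(\gamma)+\tau\big(\psi\nabla\rho(\gamma)+\dot\psi\,p\big)\cdot v_0+o(\tau),
\]
and the difference quotients are dominated by $C(H+\rho)\circ\gamma$. Letting $\tau\to0^\pm$ proves that $\dot p=\nabla\rho(\gamma)$.

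Let $\beta$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty[$. The derivative of $\Psi(\gamma,p/|p|)\beta(|p|/\varepsilon)$ has zero integral along the loop. Integrate with respect to $Q$, using \eqref{eq:nu}. The term containing $\beta'$ is at most $C\int_{\{0<\rho<\varepsilon\}}|\nabla\rho|$, and letting $\varepsilon\to0$ gives \eqref{eq:kin}.

Now take $\Psi=\varphi(x)\bar e^{\,k+1}$, with $k\ge0$. Since $e\cdot\nabla=e\,\partial+\bar e\,\db$, we obtain the moment equations familiar from \cite{GK}:
\[
\partial(\rho\,m_k)+\db(\rho\,m_{k+2})=f_k,\qquad|f_k|\le(k+1)|\nabla\rho| .
\]
If $u\in L^2$ has compact support and $\db u\in L^2$, then $\|\partial u\|=\|\db u\|=\frac12\|\nabla u\|$. Hence
\[
\|\nabla(\chi\rho\,m_{k+2})\|\le\|\nabla(\chi\rho\,m_k)\|+C(k+1)\|\chi\nabla\rho\|+C\|\rho\nabla\chi\| .
\]
Since $m_0=1$ and $m_{-k}=\overline{m_k}$, \eqref{eq:mom} follows by induction from \eqref{eq:C} with $h=1$.
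\end{proof}

The next lemma is a form of the classical fact that homotopic minimizing geodesics do not cross, see \cite{Bangert}.

\begin{lemma}\label{lem:swap}
The oriented arcs in $U$ of essential loops of $\rho$-length one can be divided into finitely many classes, in such a way that if $a$ (from $a^-$ to $a^+$) and $b$ (from $b^-$ to $b^+$) are in the same class, then
\begin{equation}\label{eq:swap}
\ell_\rho(a)+\ell_\rho(b)\le\ell_\rho([b^-,a^+])+\ell_\rho([a^-,b^+]).
\end{equation}
\end{lemma}

\begin{proof}
Identify $U$ with one of its lifts to $\widetilde\Sigma$. The lift of a loop through an arc $a\subset U$ is mapped to itself, after one period, by a deck transformation $T\ne\mathrm{id}$. We classify the arcs according to $T$. By Theorem~\ref{thm:main}\,(ii), paths of $\rho$-length one in $\widetilde\Sigma$ have bounded $g$-diameter, so only finitely many $T$ occur.

If $a$ and $b$ have the same $T$, consider the following path. Go from $b^-$ to $a^+$ along a segment, follow the first loop to $Ta^-$, go to $Tb^+$ along the image of a segment, and follow the second loop to $T^2b^-$. Its length is
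\[
2-\ell_\rho(a)-\ell_\rho(b)+\ell_\rho([b^-,a^+])+\ell_\rho([a^-,b^+]).
\]
Since $\Sigma$ is orientable, $\widetilde\Sigma/\langle T\rangle$ is a cylinder, and the path projects to a loop with winding number two. By Lemma~\ref{lem:cyl}\,(i) its length is at least $2$.
\end{proof}

\subsection{The change of the mean between two scales}

Fix a point in a compact subset of $U$. After a translation and a fixed dilation, this point is $0$ and $\overline{B_1}\subset U$. The constants below do not depend on the point. Put
\[
B^j=B_{2^{-j}},\qquad M_n=1+\max_{0\le j\le n}\Big(\fint_{B^j}\rho^2\Big)^{1/2}.
\]
Let $n$ be a large even integer and $\delta=n^{-1/2}$. Throughout this subsection we replace $\rho$ by $\rho/M_n$. This does not affect the homogeneous relations in Lemmas~\ref{lem:kin} and~\ref{lem:swap}.

Let $\chi$ be equal to $1$ on $B^{n/2}$, to $0$ outside $B_1$, and affine in $\log|x|$ in between. Then $\|\rho\nabla\chi\|\le C\delta$, so that by \eqref{eq:mom}
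\begin{equation}\label{eq:small}
\|\nabla(\chi\rho\,m_k)\|\le C(1+k^2)\,\delta\qquad(k\text{ even}).
\end{equation}
We set $\tilde\rho=\chi\rho$ and $D_j=2^{j/3}\|\nabla\rho\|_{L^{3/2}(B^j)}$. By H\"older's inequality,
\[
D_j\le C\sum_{i\ge j}2^{-(i-j)/3}\|\nabla\rho\|_{L^2(B^i\setminus B^{i+1})}.
\]
Hence $\sum_{j\ge n/2}D_j^2\le C\delta^2$, and therefore
\begin{equation}\label{eq:D}
D_j\le C\delta\quad(j\ge n/2),\qquad\sum_{j=n/2}^{2n}D_j\le C .
\end{equation}
Since $|\rho_{B^j}-\rho_{B^{j+1}}|\le CD_j$, it follows that $\rho_{B^j}\le C$ for $j\le2n$.

Fix a radial Schwartz function $\phi$ whose Fourier transform has compact support and equals $1$ near $0$. Let $\rho_j=\int\tilde\rho(x)\,4^j\phi(2^jx)\dd x$. By \eqref{eq:small} with $k=0$,
\begin{equation}\label{eq:means}
|\rho_j-\rho_{B^j}|+|\rho_{j+1}-\rho_j|\le C\delta\qquad(j\ge n/2).
\end{equation}
Bounding the increments by the $D_j$ and using \eqref{eq:D} only shows that $\rho_j$ changes by $O(1)$ between $j=n$ and $j=2n$. The next lemma gains a power of $n$.

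\begin{lemma}\label{lem:step}
There is an absolute $\epsilon>0$ with the following property. For $n$ large and $s=n^{-\epsilon}$, there are integers $j_1,j_2\in[0,n/2]$, depending only on $n$, such that
\[
|\rho_{j+1}-\rho_j|\le Cs^{1/6}\big(D_{j-j_1}+D_{j-j_2}\big)+Cn^{-2}
\]
whenever $n\le j<2n$ and $\rho_j\ge2s$.
\end{lemma}

\begin{proof}
We denote by $K$ an absolute constant, which is increased finitely many times. At the end we choose $\epsilon$ so that $\delta^{1/4}=s^{K+1}$; in particular $\delta\le s^4$.

Dilate the coordinates so that $B^j$ becomes $B_1$, keeping the values of $\rho$, and multiply $Q$ by a constant so that \eqref{eq:nu} holds with $\rho$ in place of $w$. Choose $R=2^{j_1}$ and $2L=2^{j_2}$ with $R$ within a factor $2$ of $s^{-3/2}$ and $L$ within a factor $2$ of $s^{-9/2}$. Then $\chi=1$ on $B_{2L}$. Writing $D(t)=t^{-1/3}\|\nabla\rho\|_{L^{3/2}(B_t)}$, we have $D(R)=D_{j-j_1}$ and $D(2L)=D_{j-j_2}$. The means $\rho_{B_R}$ and $\bar\rho:=\rho_{B_{2L}}$ differ from $\rho_j$ by at most $C\delta\log n$, so they lie in $[s,C]$.

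\medskip\noindent\emph{Step 1: the directions.}
We claim that there is a set $\cE=-\cE\subset\bS^1$, of bounded cardinality, such that
\begin{equation}\label{eq:exc}
\int_{B_R}\rho(x)\,\nu_x(\bS^1\setminus\cE_s)\dd x\le Cs^{-K}D(2L)^{5/4},
\end{equation}
where $\cE_t$ is the closed $t$-neighborhood of $\cE$ in $\bS^1$.

Let $F=|\nabla\rho|+|\rho-\bar\rho|/L$. Call a pair $(\gamma,t)$ with $\gamma(t)\in B_R$ \emph{good} if $\int_{t-L}^{t+L}F\circ\gamma\le s^3\bar\rho$. The arc $a=\gamma|_{[t-L,t+L]}$ lies in $B_{2L}$. By the inequalities of Chebyshev and H\"older and by \eqref{eq:nu}, the $\mathrm dt\dd Q$-measure of the pairs which are not good is at most
\[
(s^3\bar\rho)^{-5/4}(2L)^{5/4}\int_{B_{2L}}F^{5/4}\rho\le Cs^{-K}\|F\|_{L^{3/2}(B_{2L})}^{5/4}\|\rho\|_{L^6(B_{2L})}\le Cs^{-K}D(2L)^{5/4}.
\]
The last inequality follows from those of Poincar\'e and Sobolev.

Consider a good pair. By Lemma~\ref{lem:kin}, $p$ oscillates by at most $s^3\bar\rho$ along $a$, and the mean of $\big||p|-\bar\rho\big|$ along $a$ is at most $s^3\bar\rho$. So $\dot\gamma$ stays within $Cs^3$ of $e_a=p(t)/|p(t)|$. Since $R\le Cs^3L$,
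\[
|a^\pm\mp Le_a|\le Cs^3L,\qquad\ell_\rho(a)\ge(2-s^3)L\bar\rho .
\]
Suppose that two such arcs $a,b$ are in the same class of Lemma~\ref{lem:swap}. By \eqref{eq:swap}, \eqref{eq:trace} and \eqref{eq:small},
\[
2(2-s^3)L\bar\rho\le2L\bar\rho\,\big(|e_a+e_b|+Cs^3\big)+CL\delta .
\]
As $\delta\le s^3\bar\rho$, we get $\frac14|e_a-e_b|^2\le2-|e_a+e_b|\le Cs^3$. For $n$ large, the angle between $e_a$ and $e_b$ is thus less than $s$. We pick one good arc $a$ in each class which contains one, and let $\cE$ consist of the vectors $\pm e_a$. This proves \eqref{eq:exc}.

\medskip\noindent\emph{Step 2: frequencies almost orthogonal to a direction of $\cE$.}
We have $\rho_{j+1}-\rho_j=\int\tilde\rho\,G$, where $G=4\phi(2\,\cdot)-\phi$ has Fourier transform supported in a fixed annulus. We split the frequencies as in the proof of velocity averaging lemmas \cite{GLPS}. Choose even functions $c,c_1\colon\bS^1\to[0,1]$, with derivatives of order $l$ bounded by $C_ls^{-l}$, such that
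\[
c=1\text{ on }\cE_s,\quad c=0\text{ outside }\cE_{2s},\qquad c_1=1\text{ on }\cE_{3s},\quad c_1=0\text{ outside }\cE_{4s}.
\]
Write $G=G_1+G_2$, where $\widehat G_1(\xi)=c_1(\xi^\perp/|\xi|)\widehat G(\xi)$.

We call a quantity \emph{negligible} if it is $O(s^l)$ for every $l$. All the kernels used below have Fourier transform supported in the fixed annulus, with derivatives of order $l$ bounded by $C_ls^{-K-l}$. They are therefore bounded by $C_ls^{-K}(1+s|x|)^{-l}$. Now $sR\ge\frac12s^{-1/2}$, and $\|\nabla\tilde\rho\|+\tilde\rho_{B_1}\le C$. So the integral of such a kernel against $\tilde\rho$ or $\nabla\tilde\rho$ over $\{|x|\ge R/2\}$ is negligible.

Let $V=\nabla\Delta^{-1}G_1$. Its Fourier transform is bounded, and supported in a set of measure at most $Cs$. By the Hausdorff--Young inequality, $\|V\|_{L^3}\le Cs^{2/3}$. Hence, up to a negligible term,
\begin{equation}\label{eq:G1}
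\Big|\int\tilde\rho\,G_1\Big|=\Big|\int V\cdot\nabla\tilde\rho\Big|\le Cs^{2/3}R^{1/3}D(R)\le Cs^{1/6}D(R).
\end{equation}

\medskip\noindent\emph{Step 3: the other frequencies.}
Let $\bar\nu=\int_{B_R}\rho\,\nu_x\dd x/\int_{B_R}\rho$, with moments $\bar m_k$. Then
\[
\rho_{B_R}(m_k-\bar m_k)=m_k(\rho_{B_R}-\rho)+\big(\rho\,m_k-(\rho\,m_k)_{B_R}\big).
\]
By \eqref{eq:small} and Sobolev's inequality, $\|m_k-\bar m_k\|_{L^3(B_R)}\le C(1+k^2)s^{-K}\delta$ for even $k$. By \eqref{eq:exc} and \eqref{eq:D}, $\bar\nu(\bS^1\setminus\cE_s)\le Cs^{-K}\delta$. Let $\nu_0$ be the restriction of $\bar\nu$ to $\cE_s$, normalized to have mass one. If $b(x,e)$ is smooth and even in $e$, expanding it in a Fourier series in $\theta$ gives
\begin{equation}\label{eq:freeze}
\Big\|\int b(x,e)\dd(\nu_x-\nu_0)(e)\Big\|_{L^3(B_R)}\le Cs^{-K}\delta\,\sup_x\|b(x,\cdot)\|_{C^4(\bS^1)} .
\end{equation}

For $\xi\in\operatorname{supp}\widehat G_2$ and $e\in\cE_{2s}$ we have $|\xi\cdot e|\ge|\xi|\sin s$. We may therefore define $f(x)$ and $\Psi(x,e)$ by
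\[
\mathfrak m(\xi)=\int\frac{|\xi|^2}{(\xi\cdot e)^2}\dd\nu_0(e)\ge1,\qquad
\widehat f=\frac{\widehat G_2}{\mathfrak m},\qquad
\widehat\Psi(\xi,e)=\frac{c(e)\widehat f(\xi)}{i\,\xi\cdot e}.
\]
Derivatives of $\mathfrak m$ of order $l$ are bounded by $C_ls^{-l}\mathfrak m$. Consequently $|f|\le C$, and $|\partial_\xi^l\partial_\theta^{l'}\widehat\Psi|\le C_{l,l'}s^{-1-l-l'}$. By construction $e\cdot\nabla_x\Psi=c(e)f$. For $e\in\cE_s$, the Fourier transform of $e^\perp\!\cdot\nabla_x\partial_\theta\Psi$ is $-\widehat f\,(\xi\cdot e^\perp)^2/(\xi\cdot e)^2$. Hence
\begin{equation}\label{eq:symbol}
f-\int e^\perp\!\cdot\nabla_x\partial_\theta\Psi\dd\nu_0(e)=G_2 .
\end{equation}

Let $\zeta$ be a smooth cut-off between $B_{R/2}$ and $B_R$. Testing \eqref{eq:kin} with $\zeta\Psi$ shows that
\[
\int\zeta\rho f\Big(\int c\dd\nu_x\Big)\dd x+\int\zeta\,\nabla\rho\cdot\Big(\int\partial_\theta\Psi\;e^\perp\dd\nu_x\Big)\dd x
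\]
is negligible. In the first term we replace $\int c\dd\nu_x$ by $1$. By \eqref{eq:exc}, the error is at most $Cs^{-K}D(2L)^{5/4}$. In the second term we replace $\nu_x$ by $\nu_0$. Since $\Psi$ is odd in $e$, the function $\partial_\theta\Psi\,e^\perp$ is even, and by \eqref{eq:freeze} the error is at most $Cs^{-K}\delta D(2L)$. We then integrate by parts in the second term and use \eqref{eq:symbol}. Recalling that $D(2L)\le C\delta$, we obtain, up to a negligible term,
\begin{equation}\label{eq:G2}
\Big|\int\tilde\rho\,G_2\Big|\le Cs^{-K}\delta^{1/4}D(2L).
\end{equation}
We now fix $\epsilon=1/(8K+8)$, so that $s^{-K}\delta^{1/4}=s$. Negligible terms are then $O(n^{-2})$, and the lemma follows from \eqref{eq:G1} and \eqref{eq:G2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}

By Proposition~\ref{prop:sob} and \eqref{eq:min}, $\rho$ belongs to $W^{1,2}$ and is the unique solution of \eqref{eq:pb} up to null sets. Part (ii) was proved in Section~\ref{sec:lower}.

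For (i), keep the notation above and let $u_j=\max\{\rho_j,3s\}$. If $\rho_j<2s$, then $u_{j+1}=u_j$ by \eqref{eq:means}. Otherwise Lemma~\ref{lem:step} applies. Summing with the help of \eqref{eq:D}, we get $|u_j-u_n|\le Cs^{1/6}$ for $n\le j\le2n$. Put $\alpha=\epsilon/6$. Using \eqref{eq:means} again and returning to the original normalization,
\begin{equation}\label{eq:block}
|\rho_{B^j}-\rho_{B^n}|\le CM_nn^{-\alpha}\qquad(n\le j\le2n).
\end{equation}
By Poincar\'e's inequality and \eqref{eq:small}, $(\fint_{B^j}\rho^2)^{1/2}\le\rho_{B^j}+C\delta M_n$ for these $j$. So \eqref{eq:block} gives $M_{2n}\le(1+Cn^{-\alpha})M_n$, and $(M_n)$ is bounded.

Summing \eqref{eq:block} over $n,2n,4n,\dots$ now shows that $|\rho(x)-\rho_{B_{2^{-n}}(x)}|\le Cn^{-\alpha}$, uniformly in $x$. If $|x-y|\le2^{-n}$, the means of $\rho$ on $B_{2^{-n}}(x)$ and on $B_{2^{-n}}(y)$ differ by at most $Cn^{-1/2}$, by \eqref{eq:small}. This proves (i).

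For (iii), let $l(x)$ be the infimum of $\ell_\rho$ over essential loops through $x$. This function is $2$-Lipschitz for $d_\rho$, hence continuous. If $l\ge1+\varepsilon$ on a nonempty open set, dividing $\rho$ by $1+\varepsilon$ on that set gives an admissible metric of smaller area. So $l\equiv1$. The Arzel\`a--Ascoli theorem in $(\Sigma,d_\rho)$ gives a non-contractible closed curve through $x$ of $d_\rho$-length at most one. Replacing its short subarcs by almost shortest rectifiable paths shows that its length is at least one.\qed

\section{Extremal systolic metrics}\label{sec:sys}

The systole of a Riemannian surface is the least length of an essential loop. For the torus, the optimal ratio of the area to the squared systole is attained by a flat metric, by Loewner's theorem.

\begin{thm}\label{thm:sys}
Let $\Sigma$ be a closed orientable surface of genus at least two, and let $\mathfrak S$ be the infimum of the areas of smooth Riemannian metrics on $\Sigma$ with systole one. There is a hyperbolic metric $g$ whose minimal area metric $\rho^2g$ has area $\mathfrak S$. In particular, $\mathfrak S$ is attained by a metric with continuous conformal factor, which has all the properties listed in Theorem~\ref{thm:main}.
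\end{thm}

\begin{proof}
Write a minimizing sequence as $\sigma_j^2g_j$, with $g_j$ hyperbolic. An essential annulus of modulus $m$ has area at least $m$ in any admissible metric. By the collar lemma, the systoles of the $g_j$ are therefore bounded below. By Mumford's compactness theorem \cite{Mumford}, after passing to a subsequence and pulling back by diffeomorphisms, $g_j$ converges smoothly to a hyperbolic metric $g$.

Let $\rho$ be given by Theorem~\ref{thm:main} for $g$. Then $(1+o(1))\sigma_j$ is admissible for $g$, so $A(\rho)\le\mathfrak S$. Conversely, $\rho$ is a uniform limit of smooth functions $\sigma>\rho$, so $\mathfrak S\le A(\rho)$.
\end{proof}

By \eqref{eq:min}, the proof also shows that $\sigma_j\to\rho$ in $L^2$. Thus all the limits of minimizing sequences are of this form.

\section{Punctured surfaces}\label{sec:punct}

Let $\Sigma$ be a closed Riemann surface with $q\ge1$ points removed, of negative Euler characteristic. Using a holomorphic coordinate $\exp(2\pi iz)$ at each puncture, identify the ends with disjoint copies of $\{x_2\ge0\}\subset\bC/\bZ$, and take $g=|\mathrm dz|^2$ there. Let $\Sigma_L$ be the compact surface obtained by cutting the ends at height $L$.

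Loops around the punctures are essential, so admissible metrics have infinite area. Following \cite{Z91,WZ}, one minimizes the \emph{reduced area}
\[
A_\red(\sigma)=\lim_{L\to\infty}\Big(\int_{\Sigma_L}\sigma^2-qL\Big).
\]
A change of the coordinates at the punctures only adds a constant to it. If $\sigma$ is almost admissible, then $\int\sigma\dd x_1\ge1$ at almost every height, whence $\int(\sigma^2-1)\dd x_1\ge\int(\sigma-1)^2\dd x_1$. So the limit exists, and $\sigma-1$ is square integrable on the ends when it is finite.

\begin{thm}\label{thm:punct}
\begin{itemize}
\item[(i)] There is a continuous admissible metric $\rho\in W^{1,2}_\loc(\Sigma)$ of least reduced area, and every other minimizer equals $\rho$ a.e. The distance $d_\rho$ is complete and induces the topology of $\Sigma$.
\item[(ii)] Each puncture has a neighborhood on which $\rho^2g$ is a half-infinite flat cylinder of circumference one.
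\item[(iii)] Take finitely many such surfaces, disjoint flat half-cylinders as in (ii), and some disjoint pairs of punctures. Cut each of the corresponding half-cylinders at a height greater than $\frac12$, and glue the paired circles by arbitrary orientation-reversing isometries. The resulting metric is the minimal area metric of each component of the new surface.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Existence.} The metric equal to a large constant on $\Sigma_1$ and to $1$ elsewhere is admissible, and has finite reduced area. Let $\rho_L$ be the metric constructed in Section~\ref{sec:dual} on $\Sigma_L$, and $a(L)=A(\rho_L)-qL$. For $L<L'$, the restriction of $\rho_{L'}$ to $\Sigma_L$ is admissible, by Proposition~\ref{prop:sob}. By \eqref{eq:min} and the bound on horizontal circles,
\[
\|\rho_{L'}-\rho_L\|^2_{L^2(\Sigma_L)}\le a(L')-a(L),\qquad
\|\sigma-\rho_L\|^2_{L^2(\Sigma_L)}\le A_\red(\sigma)-a(L)
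\]
for every almost admissible $\sigma$ on $\Sigma$. Hence $a(L)$ increases to a finite limit $a_\infty$, and $\rho_L$ converges in $L^2_\loc$ to some $\rho$ with $A_\red(\rho)\le a_\infty$.

By \eqref{eq:C}, the convergence is also weak in $W^{1,2}_\loc$, and $\rho$ satisfies \eqref{eq:C}. The lengths of piecewise smooth loops converge, so $\rho$ is admissible by Lemma~\ref{lem:smooth}. Passing to the limit in the second inequality gives
\begin{equation}\label{eq:minred}
A_\red(\sigma)\ge A_\red(\rho)+\|\sigma-\rho\|^2\qquad\text{for every almost admissible }\sigma .
\end{equation}
As in Section~\ref{sec:lower}, $d_\rho$ induces the topology of $\Sigma$. Its completeness will follow from (ii), and the continuity of $\rho$ is proved last.

\medskip\noindent\emph{Proof of (ii).}
Fix an end. Since $\rho-1\in L^2$ there, Lemma~\ref{lem:curve} applies with $r=1/100$ and uniform constants at all points of large height. So there are heights $0<y_0<y_1$ such that every path from height $y_0$ to height $y_1$ has $\rho$-length at least $2$.

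By Lemma~\ref{lem:cyl} there is $u=x_1+v$ on $E=\{x_2>y_0\}$ with $|\nabla u|\le\rho$. Let $E'=\{y_1<x_2<y_2\}$, with $y_2$ arbitrary, and let $\varphi\in C_c^\infty(E')$. Define $\sigma=|\nabla(u+\varphi)|$ on $E'$ and $\sigma=\rho$ elsewhere. Then $\frac12(\rho+\sigma)$ is almost admissible. Indeed, loops missing $E'$ keep their length. Loops inside $E$ are controlled because $\sigma\ge|\nabla(u+\varphi)|$ on $E$. All other loops have $\rho$-length at least $2$.

By \eqref{eq:minred} and convexity, $\int_{E'}|\nabla(u+\varphi)|^2\ge\int_{E'}\rho^2$. Taking $\varphi=0$ shows that $\rho=|\nabla u|$ on $E'$, and then the same inequality shows that $u$ is harmonic. So $f=2\partial u$ is holomorphic on $\{x_2>y_1\}$, with $|f|=\rho$ and $\re\int_0^1f\dd x_1=1$.

Since $|f|-1\in L^2$, the function $f$ is bounded near the puncture and has a limit there, of modulus one and real part one. Thus $f=1+O(\exp(-2\pi x_2))$. If $z'$ is a primitive of $f$, then $\exp(2\pi iz')$ is a holomorphic coordinate at the puncture, and $\rho|\mathrm dz|=|\mathrm dz'|$.

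\medskip\noindent\emph{Proof of (iii).}
Now let $\Sigma$ be the disjoint union of the given surfaces, and let $x_1,x_2$ be the flat coordinates on the half-cylinders which are cut. Let $\widehat\Sigma$ and $\widehat\rho$ be the glued surface and metric. An essential loop which misses the seams is essential in $\Sigma$. A loop which meets a seam either stays in the flat neck around it, or has length greater than one. So $\widehat\rho$ is admissible.

Let $\sigma$ be admissible on $\widehat\Sigma$, with finite (reduced) area. Choose $\frac12<y<y'$ below all the cutting heights, and let $\Sigma'$ be $\Sigma$ with the parts $\{x_2\ge y\}$ of these half-cylinders removed. The seams are essential, so $\sigma$ is admissible on $\Sigma'$ and on the necks. On each cut cylinder take $v$ from Lemma~\ref{lem:cyl}, with $|\nabla(x_1+v)|\le\sigma$. Let $\chi(x_2)$ be smooth, equal to $1$ below $y$ and to $0$ above $y'$. For small $t>0$, define on $\Sigma$
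\[
\sigma_t=(1-t)\rho+t\sigma\quad\text{on }\Sigma',\qquad\sigma_t=|\nabla(x_1+t\chi v)|\quad\text{on }\Sigma\setminus\Sigma'.
\]
This metric is almost admissible. For loops in $\Sigma'$ this is clear. On each half-cylinder $\{x_2>0\}$ we have $\sigma_t\ge|\nabla(x_1+t\chi v)|$. Any other loop crosses a strip $\{0<x_2<y\}$ twice, and so has length at least $2y(1-t)\ge1$.

On $\Sigma\setminus\Sigma'$ we have $\int(\sigma_t^2-1)=O(t^2)$, because $\int\partial_{x_1}(\chi v)\dd x_1=0$. Let $A'$ denote the area of $\Sigma'$, reduced at the remaining punctures. By \eqref{eq:minred} and convexity, $0\le t(A'(\sigma)-A'(\rho))+O(t^2)$. Hence $A'(\sigma)\ge A'(\rho)$. The set $\widehat\Sigma\setminus\Sigma'$ consists of flat cylinders, on which $\int\sigma^2\ge\int\widehat\rho^{\,2}$ by the bound on horizontal circles. Therefore $\widehat\rho$ is minimal.

\medskip\noindent\emph{Continuity.}
Glue $\Sigma$ to its mirror image at all the punctures. By (iii) we obtain the minimal area metric of a closed surface, which is continuous by Theorem~\ref{thm:main}. So $\rho$ is continuous.
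\end{proof}

\section{Conclusion and comments}

Minimal area metrics exist as continuous metrics on all closed Riemann surfaces of positive genus and on all punctured ones of negative Euler characteristic. One cannot ask for the factor to be positive everywhere, or Lipschitz. On the thrice-punctured sphere the metric comes from a quadratic differential with simple zeros \cite{Z91}, near which $\rho$ behaves like $|z|^{1/2}$. By Theorem~\ref{thm:punct}\,(iii), the same behavior occurs on closed surfaces.

Our modulus of continuity is probably not optimal. We do not know whether $\rho$ is always $C^{1/2}$, and we do not prove the piecewise smoothness assumed in \cite{Calabi,Bryant}.

The arguments of Sections~\ref{sec:main} and~\ref{sec:lower} are local, and rest on the invariance of the family of loops under diffeomorphisms close to the identity. The topology of the surface enters the regularity proof only through Lemma~\ref{lem:swap}. That lemma fails for one-sided loops, as the round projective plane shows, and the continuity of extremal metrics on non-orientable surfaces remains open.

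\end{document}
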